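\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\wt}{\widetilde}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BG}{\mathbf G}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CY}{\mathcal Y}
\newcommand{\bD}{\mathbf D}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Qlp}{\overline{\mathbb Q}_{\ell'}}
\newcommand{\Van}{\on{Van}}
\newcommand{\End}{\on{End}}
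\newcommand{\Tr}{\on{Tr}}

\begin{document}

\title[Cup products of companions]{Cup products of companions and independence of $\ell$ for the pro-algebraic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a smooth projective variety over $\overline\BF_p$ that lifts to characteristic zero, the passage from arithmetic $\ell$-adic local systems to their companions preserves cohomology together with all cup products.

\medskip

It follows that the pro-algebraic fundamental group attached to these local systems is independent of $\ell$, unipotent radical included, and that companions have isomorphic deformation rings.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is the problem?}

\sssec{}

Let $X$ be a smooth connected projective variety over $k=\overline\BF_p$. Fix primes $\ell,\ell'\neq p$ and a field isomorphism $\iota:\Ql\to\Qlp$.

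\medskip

Call an irreducible lisse $\Ql$-sheaf $V$ on $X$ \emph{arithmetic} if it descends to a model of $X$ over a finite field. The descent can be chosen with determinant of finite order. By L.~Lafforgue, Deligne and Drinfeld \cite{La,De2,Dr1}, it then has a \emph{companion}: a lisse $\Qlp$-sheaf whose Frobenius traces are obtained by applying $\iota$. Back on $X$, this gives a bijection $V\mapsto V'$ between arithmetic $\ell$-adic and $\ell'$-adic sheaves. We extend it to direct sums.

\sssec{}

The philosophy of motives predicts that $V$ and $V'$ are two realizations of one object, so that no cohomological construction can tell them apart. In particular, one expects positive answers to the following questions:

\begin{enumerate}
\item Are the cup products on the cohomology of companions the same?
\item Is the tensor category of all iterated extensions of arithmetic sheaves independent of $\ell$?
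\item Do companions have the same deformation theory?
\end{enumerate}

\sssec{}

The known results concern invariants that are determined by Frobenius traces. By purity, $H^i(X,V)$ and $H^i(X,V')$ have the same dimension. Drinfeld \cite{Dr2}, extending work of Chin \cite{Ch}, proved that the pro-semisimple completion of the fundamental group is independent of $\ell$; this concerns the semisimple objects in (2).

\medskip

Pridham \cite{Pr} used weights to show that the unipotent radical is presented by cup products, so that (2) reduces to (1). The case of constant coefficients, i.e., of the unipotent completion, is the subject of \cite{CL}.

\medskip

As for (3), Esnault and Groechenig \cite{EG} use the equality $\dim H^1(X,\End V)=\dim H^1(X,\End V')$. It compares the tangent spaces of the deformation rings, and shows that companions preserve \emph{reduced} isolated points of moduli. It says nothing about the equations, and non-reduced isolated points do exist \cite{dJEG}.

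\ssec{What is proved here?}

\sssec{}

We say that $X$ is \emph{liftable} if it is the special fiber of a smooth projective scheme over a complete discrete valuation ring $\CO$ of characteristic $0$ with residue field $k$. We answer all three questions for such $X$, with no restriction on $p$, $\ell$, $\ell'$, the ranks or the monodromy groups.

\medskip

Let $(V_i)$ be a countable family of arithmetic sheaves, of ranks $r_i$, and set $\BG=\prod_i GL_{r_i}$. A finite-dimensional representation $T$ of $\BG$ defines lisse sheaves $T(V)$ and $T(V')$ on $X$.

\begin{thm}\label{t:main}
Let $X$ be liftable. There exist $\iota$-linear graded bijections
$$\phi_T:H^*(X,T(V))\to H^*(X,T(V')),$$
natural in $T$ and compatible with cup products.
\end{thm}

\sssec{}

Let $\on{Lisse}^{\on{ar}}_\ell(X)$ be the Tannakian category of lisse $\Ql$-sheaves on $X$ all of whose irreducible subquotients are arithmetic, and let $\Pi_\ell$ be its Tannaka group.

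\begin{thm}\label{t:pi}
Let $X$ be liftable. There is an $\iota$-linear tensor equivalence
$$\on{Lisse}^{\on{ar}}_\ell(X)\simeq\on{Lisse}^{\on{ar}}_{\ell'}(X)$$
that sends each irreducible object to its companion. In particular, $\Pi_\ell\otimes_\iota\Qlp\simeq\Pi_{\ell'}$.
\end{thm}

\sssec{}

Choose an embedding $\CO\subset\BC$, and let $X_\BC$ be the resulting complex fiber. Identify $\Ql$ and $\Qlp$ with $\BC$, compatibly with $\iota$. By specialization, semisimple lisse sheaves of rank $r$ on $X$ give points of the moduli scheme $M_B(X_\BC,r)$ of complex local systems.

\begin{thm}\label{t:def}
Let $X$ be liftable, and let $V$ be a direct sum of arithmetic sheaves, of total rank $r$. The completed local rings of $M_B(X_\BC,r)$ at $V$ and at $V'$ are isomorphic. For $V$ irreducible, the same holds for the moduli schemes with fixed determinant.
\end{thm}

Thus companions preserve local dimension, smoothness and multiplicity. In particular, they preserve rigidity, whether or not the point is reduced.

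\begin{rem}
We do not know how to remove the liftability hypothesis. By generic flatness of the Hilbert scheme, it holds for all smooth $X\subset\BP^N$ of given degree once $p$ is large in terms of $N$ and the degree.

\medskip

A lifting does not by itself compare $V$ with $V'$, since the two complex local systems are not known to be conjugate under $\on{Aut}(\BC)$. We use it only to apply Hodge theory to each of them separately.
\end{rem}

\ssec{How is it proved?}

\sssec{}

A system of tensors whose orbit is closed is determined by its complete contractions. For cup products, closedness follows from the Hodge--Riemann relations. The contractions are intersection numbers of cycles with coefficients that involve the \emph{inverse} of the Lefschetz operator. (For constant coefficients, they are intersection numbers of Andr\'e's motivated cycles \cite{An}.) The trace formula does not compute them.

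\medskip

We reach such a number $c_\ell$ through discriminants. Take a complete intersection $Y$ containing the cycle. On the orthogonal complement of the cycle in the vanishing cohomology of $Y$, a suitable Frobenius element has no eigenvalue $\pm1$, and then its characteristic polynomial gives the discriminant. This shows that many expressions $(1-c_\ell y)(1-c_\ell y')$, with $y,y'\in\BQ$, agree modulo squares with a rational number independent of $\ell$. Hodge theory confines the $c_\ell$ to a finite set of algebraic numbers, and Chebotarev's theorem then forces them to be equal.

\sssec{}

Several ingredients are borrowed. Separating the fixed from the vanishing cohomology by monodromy goes back to Deligne and Katz--Messing \cite{De1,KM}. Hypersurfaces through a given subvariety were studied over $\BC$ by Otwinowska and Saito \cite{OS}; we compute their monodromy by the method of moments of Larsen and Katz \cite{Ka}. For related uses of quadratic forms on $\ell$-adic cohomology with constant coefficients, see \cite{EJ,Sig}.

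\ssec{Structure of the paper}

In Sect.~\ref{s:main} we state our result on intersection numbers, Theorem~\ref{t:numbers}, and deduce Theorem~\ref{t:main} from it. In Sect.~\ref{s:appl} we prove Theorems~\ref{t:pi} and~\ref{t:def}. In Sect.~\ref{s:red} we reduce Theorem~\ref{t:numbers} to the case of one subvariety and rational traces, which is treated in Sect.~\ref{s:disc}. The appendix supplies the Hodge theory.

\ssec{Conventions}

Varieties and subvarieties are smooth, projective and connected, and are taken over $k$ unless stated otherwise. Cohomology is geometric. The prime $\ell$ is always different from $p$. We trivialize $\BZ_\ell(1)$ over $k$, and write Tate twists only when Frobenius acts. The hyperplane class of a projective space is denoted $h$.

\section{Intersection numbers and cup products}\label{s:main}

In this section we introduce the intersection numbers, state their independence of $\ell$, and derive Theorem~\ref{t:main}.

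\ssec{Compatible systems: recollections}

\sssec{}

Let $E$ be a finite Galois extension of $\BQ$, and let $\lambda$ run over the embeddings $E\to\Ql$, for all $\ell$. An \emph{$E$-system} on a variety $M$ is a family of lisse sheaves $V_\lambda$ on a model $M_0$ over a finite field, pure of weight $0$, whose trace functions are $\lambda\circ t$ for one $E$-valued function $t$. We enlarge $E$ and the finite field freely. Systems are stable under duals, tensor products and pullbacks.

\medskip

By \cite{La,De2,Dr1}, every irreducible lisse sheaf on $M_0$ with determinant of finite order belongs to an $E$-system for some $E$. By \cite{De1}:

\begin{itemize}
\item Each $V_\lambda$ is semisimple on $M$;
\item $H^i(M,V_\lambda)$ is pure of weight $i$. Hence its Frobenius polynomial comes from a polynomial over $E$ independent of $\lambda$, and its dimension is independent of $\lambda$;
\item The weak and hard Lefschetz theorems hold with coefficients in $V_\lambda$.
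\end{itemize}

\sssec{}

Let $d=\dim M$ and let $L\in\on{Pic}(M)_\BQ$ be ample. By hard Lefschetz, $L$ extends to an action of $\mathfrak{sl}_2$ on $H^*(M,V_\lambda)$, with lowering operator $\Lambda$. Set
$$w=\exp(L)\exp(-\Lambda)\exp(L):H^n\to H^{2d-n}.$$
For $x$ primitive of degree $d-m$, we have
\begin{equation}\label{e:w}
w(L^ix/i!)=(-1)^iL^{m-i}x/(m-i)!.
\end{equation}
On a product of varieties, $w$ is the tensor product of the operators of the factors. Replacing $L$ by $aL$ multiplies $w$ by $a^{d-n}$ on $H^n$.

\ssec{The statement}

\sssec{}

A \emph{probe} for $(M,L,V)$ consists of:

\begin{itemize}
\item A morphism of varieties $f:Z\to M$ with $\dim H^0(Z,f^*V_\lambda)=1$;
\item For every $\lambda$, sections $s$ of $f^*V_\lambda$ and $s^\vee$ of $f^*V^*_\lambda$ with $\langle s,s^\vee\rangle=1$;
\item A subalgebra $\CA\subset\on{CH}^*(Z)_\BQ$, generated by the Chern classes of finitely many vector bundles, that contains $f^*L$ and an ample class.
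\end{itemize}

Note that $\CA$ is finite-dimensional. Two probes $Z,Z'$ define a bilinear form on $\CA\times\CA'$:
$$\beta_\lambda^{Z,Z'}(\alpha,\alpha')=\int_M f_*(\alpha s)\cup w f'_*(\alpha's'^\vee)\in\Ql.$$

We call $\bD=(M,L,V,Z,Z')$ a \emph{datum}, and write $\beta_\lambda=\beta^{Z,Z'}_\lambda$. One can take products of data, and the form of a product is the tensor product of the forms.

\sssec{}

A family of scalars indexed by $\lambda$ is \emph{bounded} if all its members are roots of one non-zero polynomial over $\BQ$. Bounded families form a $\BQ$-algebra. A datum is \emph{bounded} if every value of each of the four forms $\beta^{Z,Z}$, $\beta^{Z,Z'}$, $\beta^{Z',Z}$, $\beta^{Z',Z'}$ is bounded.

\medskip

A \emph{common point} of a datum is a point $x\in M$ whose scheme-theoretic preimages in $Z$ and in $Z'$ are single reduced points. It gives two \emph{local pairings}, $\langle s,s'^\vee\rangle_x$ and $\langle s',s^\vee\rangle_x$.

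\begin{thm}\label{t:numbers}
Let $\bD$ be a bounded datum, with $V$ geometrically irreducible and non-constant, and $\dim Z,\dim Z'\geq2$. Suppose that at some common point the local pairings are non-zero rational numbers independent of $\lambda$. Then
$$\iota(\beta_\lambda(\alpha,\alpha'))=\beta_{\iota\lambda}(\alpha,\alpha')$$
for all $\lambda:E\to\Ql$ and all homogeneous $\alpha,\alpha'$ of positive degree.
\end{thm}

\sssec{}

Besides this theorem, we need the following consequence of Simpson's work, proved in Appendix~\ref{s:Hodge}. Recall that semisimple complex local systems on a complex projective manifold carry harmonic metrics \cite{Co}, and that harmonic metrics are stable under duals, tensor products and pullbacks \cite{Si1}.

\begin{prop}\label{p:Hodge}
For a local system $W$ with a harmonic metric on a complex projective manifold $M$, there is an antilinear graded bijection $J:H^*(M,W)\to H^*(M,W^*)$ such that:

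\smallskip

\noindent{\em(a)} $J$ commutes with cup products, pullbacks and Gysin maps. It is given by the metric on $H^0$, and it fixes the Chern classes of algebraic vector bundles.

\smallskip

\noindent{\em(b)} For any ample class, $(-1)^{n(n+1)/2}\int_M x\cup wJy$ is a positive definite Hermitian form on $H^n(M,W)$.
\end{prop}

\ssec{Mechanism of the proof of Theorem~\ref{t:main}}

\sssec{}

A lisse sheaf on the special fiber of a smooth projective $\CO$-scheme defines a local system on the complex fiber with the same cohomology. This identification respects products, pullbacks, Chern classes and integration. Irreducible sheaves stay irreducible, because specialization of fundamental groups is surjective. Hence, after a choice of $\Ql\simeq\BC$, Proposition~\ref{p:Hodge} applies to everything that is defined over $\CO$.

\sssec{}

A \emph{word} $T$ is a non-empty finite sequence of letters $V_i$ and $V_i^*$. We write $T$ also for their tensor product on $X$, and $T^\boxtimes$ for their external product on $X^{|T|}$. We write $T^*$ for the dual word and $T'$ for the word formed by the companions.

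\medskip

A \emph{vertex} $v$ is a sequence of words $T_1,\dots,T_j$, called its \emph{legs}, together with a partition of all their letters into pairs $\{V_i,V_i^*\}$. The identity endomorphisms of the $V_i$ give a section $s_v$ of $T_1\otimes\dots\otimes T_j$. Pushing it forward along the diagonal $X\to X^j$, we obtain
$$\tau_v\in H^*(X,T_1)\otimes\dots\otimes H^*(X,T_j).$$
Define $\tau'_v$ in the same way for the companions. We will prove:

\begin{prop}\label{p:tensors}
Given finitely many vertices, there exist $\iota$-linear graded bijections $\phi_T:H^*(X,T)\to H^*(X,T')$, one for each word that occurs as a leg, which carry each $\tau_v$ to $\tau'_v$.
\end{prop}

\sssec{}

Let us deduce Theorem~\ref{t:main}. The conditions imposed by all vertices form a countable system of polynomial equations in the matrix entries of the $\phi_T$ and of their inverses. Every finite subsystem has a solution. Since $\Qlp$ is uncountable and algebraically closed, so does the entire system.

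\medskip

The tensor of the tautological vertex with legs $T,T^*$ is inverse to the Poincar\'e pairing, so $\phi$ preserves these pairings. Therefore it preserves the functionals
$$x_1\otimes\dots\otimes x_j\mapsto\int_X\langle s_v,x_1\cup\dots\cup x_j\rangle,\qquad x_i\in H^*(X,T_i^*).$$

By the first fundamental theorem of invariant theory, the $\BG$-morphisms between two words are spanned by pairings of letters. So the case $j=2$ says that $\phi$ is natural for such morphisms. The case $j=3$ says that it respects cup products. Finally, every representation of $\BG$ is a direct summand of a sum of words, so $\phi$ extends uniquely to all representations.

\qed[Theorem~\ref{t:main}]

\ssec{Proof of Proposition~\ref{p:tensors}: invariant theory}

\sssec{}

For a word $T$, let $B_T=B_{T^*}$ be the blow-up of $X^{|T|}\times\BP^2$ along $X\times\{0\}$, where $X$ is embedded diagonally and $0\in\BP^2$ is a coordinate point. Let $D_T$ be the exceptional divisor. The variety $B_T$ is defined over $\CO$; choose an ample class $L_T$ defined over $\CO$.

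\medskip

The strict transform of $X\times\BP^2$ is $X\times\on{Bl}_0\BP^2$, and it meets $D_T$ in $X\times\BP^1$. Pullback to $X\times\BP^1$, followed by pushforward, gives
$$\gamma:H^*(X,T)\to H^*(B_T,T^\boxtimes).$$
This map is injective. Indeed, pull back $y\in H^*(X,T^*)$ to $D_T$ and push it forward to $B_T$; the result pairs with $\gamma(x)$ to $-\int_Xx\cup y$.

\medskip

For $x\in H^n(X,T)$ and $y\in H^n(X,T^*)$, set
$$b(x,y)=\pm\int_{B_T}\gamma(x)\cup w\gamma(y),$$
with the sign of Proposition~\ref{p:Hodge}(b). Then $b(x,Jy)$ is a positive definite Hermitian form on $H^n(X,T)$.

\sssec{}

Let $R$ be the direct sum, over the given vertices $v$, of the spaces that contain the $\tau_v$. It is a representation of
$$G=\prod_{T,n}GL(H^n(X,T)),$$
and it contains $\tau=(\tau_v)$. Let $v^*$ be the vertex with the dual legs. Applying $b$ to each leg turns $(\tau_{v^*})$ into an element $\tau^\sharp\in R^*$.

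\medskip

We claim that the orbit of $(\tau,\tau^\sharp)\in R\oplus R^*$ is closed. Indeed, $J\tau_v=\tau_{v^*}$ by Proposition~\ref{p:Hodge}(a), so $\tau^\sharp$ is the Hermitian dual of $\tau$. Hence, for $g\in G$,
$$\|g\tau\|^2+\|g\tau^\sharp\|^2\geq2|\tau^\sharp(\tau)|=\|\tau\|^2+\|\tau^\sharp\|^2.$$
An orbit that contains a vector of minimal length is closed, by Kempf--Ness \cite{KN}.

\sssec{}

The same applies to the companions, whose cohomology groups have the same dimensions. Since invariant functions separate closed orbits, it suffices to show that $\iota$ matches the values of all $G$-invariant polynomials on the two pairs.

\medskip

These polynomials are spanned by complete contractions. A contraction is specified by:

\begin{itemize}
\item Two lists of vertices, $v_1,\dots,v_m$ and $u_1,\dots,u_{m'}$;
\item A bijection between the legs of the two lists that preserves words. We call a matched pair of legs an \emph{edge}, and let $\CE$ be the set of edges;
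\item A degree $n_e$ for each $e\in\CE$.
\end{itemize}

Its value $I(n)$ is obtained by pairing, by means of $b$, the components of multidegree $n=(n_e)$ of $\bigotimes\tau_{v_i}$ and $\bigotimes\tau_{u_i^*}$.

\ssec{Proof of Proposition~\ref{p:tensors}: the contractions}

We now realize $I(n)$ as an intersection number. All constructions in this subsection take place over $\CO$.

\sssec{}

If all the $V_i$ that occur are constant, then $I(n)$ is computed in the rational singular cohomology of complex fibers, and there is nothing to prove. Assume that they are not, and include them in $E$-systems. For positive integers $a_e$, set
$$M=\prod_{e}B_{T_e},\qquad L=\sum_ea_eL_{T_e},\qquad V=\boxtimes_e\,T_e^\boxtimes.$$
The system $V$ is geometrically irreducible and non-constant.

\sssec{}

Let $2N$ be the total number of letters on the edges, and let $P=(\BP^2)^\CE$, so that $M$ is a blow-up of $X^{2N}\times P$. The first list of vertices defines partial diagonals
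$$X^m\subset X^N\subset X^{2N}.$$
On $X^N$, paired letters have equal coordinates. On $X^m$, all letters of one vertex do.

\medskip

Let $C_e\subset X^N\times P$ be the preimage of the center of the $e$-th blow-up. \'Etale locally, the $C_e$ form an arrangement of linear subspaces, and all their intersections are smooth over $\CO$. Blow up the strict transforms of these intersections, in order of increasing dimension. The result $Z$ is smooth and projective, and each $C_e$ pulls back to a Cartier divisor on it; this is the wonderful model of \cite{DCP,Li}. We thus obtain $f:Z\to M$.

\medskip

By Schur's lemma, $H^0(Z,f^*V_\lambda)$ is a line, spanned by the product $s$ of the identity endomorphisms. Let $s^\dagger$ be the analogous section of $f^*V_\lambda^*$. Then $\langle s,s^\dagger\rangle$ is a product of ranks, and we set $s^\vee=s^\dagger/\langle s,s^\dagger\rangle$.

\medskip

Let $Z_1\subset Z$ be the strict transform of $X^m\times P$. It is flat over $\CO$ and maps birationally onto $X^m\times(\on{Bl}_0\BP^2)^\CE\subset M$. On the special fiber, put $\alpha=[Z_1]\cdot\prod_ef^*D_{T_e}$. By the projection formula,
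$$f_*(\alpha s)=\gamma^{\otimes\CE}\Bigl(\bigotimes\tau_{v_i}\Bigr).$$
Resolving the structure sheaf of $Z_1$, we see that $\alpha$ is a polynomial in the Chern classes of vector bundles defined over $\CO$. So we can choose an algebra $\CA\ni\alpha$, generated by such classes, that makes $Z$ a probe.

\medskip

The second list gives $Z'$ and $\alpha'$ in the same way. We obtain
\begin{equation}\label{e:contr}
\langle s',s'^\dagger\rangle\cdot\beta_\lambda(\alpha,\alpha')=\sum_n\pm I(n)\prod_ea_e^{c_e-n_e},
\end{equation}
where the signs and the integers $c_e$ do not depend on $\lambda$.

\sssec{}

We check the hypotheses of Theorem~\ref{t:numbers}. Take a point of $M$ whose coordinates in $X^{2N}$ are all equal and whose coordinates in $P$ are all different from $0$. It is a common point, and its local pairings are quotients of products of ranks.

\medskip

It remains to prove boundedness. Replace the $V_i$ by arbitrary irreducible complex local systems $W_i$ on $X_\BC$, of the same ranks. Let $\xi,\eta$ be two classes of the same degree, each of the form $f_*(\alpha_1s)$ or $f'_*(\alpha_1's')$ with $\alpha_1\in\CA$, $\alpha_1'\in\CA'$. Let $\xi^\dagger,\eta^\dagger$ be obtained by using $s^\dagger,s'^\dagger$ instead. Consider
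$$F_1=\int\xi\cup w\eta^\dagger,\qquad F_2=\int\eta\cup w\xi^\dagger$$
as functions of the monodromy matrices of the $W_i$.

\medskip

These functions are constructible and defined over $\BQ$. Indeed, cohomology, products and pullbacks are computed by finite cochain complexes whose entries are regular functions of the matrices, while Gysin maps and $\Lambda$ are determined by linear equations.

\medskip

By Proposition~\ref{p:Hodge}, we have $\xi^\dagger=J\xi$ and $\eta^\dagger=J\eta$, and so $F_2=\overline{F_1}$. Thus $F_1+F_2$ and $\sqrt{-1}\,(F_1-F_2)$ take real values. A constructible subset of $\BC$ contained in $\mathbb R$ is finite. Hence the image of $F_1$ is finite. Being stable under $\on{Aut}(\BC)$, it consists of algebraic numbers. This proves that the datum is bounded.

\sssec{}

By Theorem~\ref{t:numbers}, $\iota$ matches the left-hand sides of \eqref{e:contr} for the $V_i$ and for the $V_i'$. As the $a_e$ are arbitrary, it matches each $I(n)$.

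\qed[Proposition~\ref{p:tensors}]

\section{Fundamental groups and deformation rings}\label{s:appl}

In this section we combine Theorem~\ref{t:main} with two known quadratic presentations.

\ssec{Proof of Theorem~\ref{t:pi}}

\sssec{}

Let $R_\ell$ be the pro-reductive quotient of $\Pi_\ell$, and let $\mathbb O_\ell$ be the ind-lisse sheaf of algebras given by its regular representation. Pridham \cite[Sects.~1.2 and 2.2]{Pr} shows that $\Pi_\ell$ is the semidirect product of $R_\ell$ with a pro-unipotent group. Its Lie algebra is, $R_\ell$-equivariantly, the quotient of the free pro-nilpotent Lie algebra on $H^1(X,\mathbb O_\ell)^*$ by the image of the dual of the cup product
$$\Lambda^2H^1(X,\mathbb O_\ell)\to H^2(X,\mathbb O_\ell).$$

So it suffices to find a tensor equivalence $\on{Rep}(R_\ell)\simeq\on{Rep}(R_{\ell'})$ that sends irreducible objects to their companions and identifies the functors $H^*(X,-)$, together with cup products. (The choice of fiber functor is immaterial, since the coefficient field is algebraically closed.)

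\sssec{}

There are only countably many arithmetic sheaves: restrict to a curve whose fundamental group surjects onto that of $X$, and apply \cite{La}. Apply Theorem~\ref{t:main} to the family of all of them. Every object of $\on{Rep}(R_\ell)$ is then isomorphic to some $T(V)$, and
$$\on{Hom}(T_1(V),T_2(V))=H^0(X,(T_1^*\otimes T_2)(V)).$$

Composition of morphisms, their tensor products, and their action on cohomology are all expressed through cup products and morphisms of $\BG$-representations. Hence $T(V)\mapsto T(V')$, with $\phi$ acting on morphisms, is the required equivalence.

\qed[Theorem~\ref{t:pi}]

\ssec{Proof of Theorem~\ref{t:def}}

By Goldman--Millson and Simpson (\cite{GM}, \cite[Sect.~10]{Si2}), the formal completion of $M_B(X_\BC,r)$ at a semisimple local system $V$ is the formal completion at the origin of
$$\{x\in H^1(X_\BC,\End V)\mid x\cup x=0\}/\!/\on{Aut}(V).$$
For irreducible $V$ and fixed determinant, one uses the traceless part of $\End V$ instead.

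\medskip

These schemes depend only on the graded algebra $H^*(X,\End V)$ and on its traceless summand. Both are preserved by Theorem~\ref{t:main}.

\qed[Theorem~\ref{t:def}]

\section{Reduction to one subvariety}\label{s:red}

In this section we reduce Theorem~\ref{t:numbers} to Proposition~\ref{p:single}, which concerns a single subvariety and a system with rational traces.

\ssec{Removing the normalization}

\sssec{}

Call two forms \emph{proportional} if they differ by a non-zero scalar. We will prove:

\begin{thm}\label{t:proj}
Let $\bD$ be a bounded datum with $V$ geometrically irreducible, $\dim M\geq1$, and $\beta_\lambda\neq0$ for all $\lambda$. Then $\iota\circ\beta_\lambda$ is proportional to $\beta_{\iota\lambda}$.
\end{thm}

To find the scalar, we make local pairings appear among the values of $\beta$.

\begin{lem}\label{l:blow}
Let $\bD$ be a bounded datum with $H^0(M,V_\lambda)=0$ and $\dim Z,\dim Z'\geq2$. Let $S$ be a finite set of common points whose local pairings are bounded. Blowing up $S$ yields a bounded datum $\wt\bD$, such that each of the following is the value of $\wt\beta_\lambda$ on a pair of classes independent of $\lambda$:

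\smallskip

\noindent{\em(a)} $\langle s,s'^\vee\rangle_x$, for $x\in S$;

\smallskip

\noindent{\em(b)} $\beta_\lambda(\alpha,\alpha')$, for $\alpha,\alpha'$ homogeneous of positive degree.
\end{lem}

\begin{proof}
Let $\wt M$, $\wt Z$, $\wt Z'$ be the blow-ups. Let $D_x\subset\wt M$ be the exceptional divisors, and set $\wt L=aL-\sum D_x$ with $a\gg0$. Adjoin the exceptional divisors to $\CA$ and $\CA'$. We have
$$H^*(\wt M,V_\lambda)=H^*(M,V_\lambda)\oplus\bigoplus_{x\in S}\ \bigoplus_{j=1}^{d-1}V_{\lambda,x}\cdot D_x^j.$$

Since $H^0(M,V_\lambda)$ and $H^{2d}(M,V_\lambda)$ vanish, $\wt L$ acts as $aL$ on the first summand and preserves the summand of each $x$. These summands are mutually orthogonal for the Poincar\'e pairing. On the summand of $x$, the form $\int y\cup wy'$ is the pairing on the stalk, tensored with a form over $\BQ$ that depends only on $d$.

\medskip

For $\alpha\in\CA$ of positive degree, the pushforward of $\alpha s$ from $\wt Z$ is $f_*(\alpha s)$, in the first summand. This gives (b). For $\alpha=1$ one has to add rational multiples of the classes $s(x)D_x^j$, and the exceptional classes of $\wt Z$ give only such multiples. So $\wt\bD$ is bounded. Finally, a line in the exceptional divisor of $\wt Z$ gives $\pm s(x)D_x^{d-1}$, and (a) follows from \eqref{e:w}.
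\end{proof}

\sssec{}

In the situation of Theorem~\ref{t:numbers}, blow up the given common point and apply Theorem~\ref{t:proj}. By (a), the forms are non-zero and the scalar is $1$. Now (b) gives the assertion.

\qed[Theorem~\ref{t:numbers}]

\ssec{Reduction to rational traces}

We deduce Theorem~\ref{t:proj} from the next statement, in which $V$ may be reducible.

\begin{prop}\label{p:rat}
For a bounded datum with $E=\BQ$, the forms $\iota\circ\beta_\ell$ and $\beta_{\ell'}$ are proportional.
\end{prop}

\sssec{}\label{sss:norm}

First, let $\bD$ be any bounded datum, and set $\Gamma=\on{Gal}(E/\BQ)$. Choose a variety $C$ with a free action of $\Gamma$ \cite{Se}, and an invariant ample class $L_C$ on it. Set
$$\pi:M^\Gamma\times C\to(M^\Gamma\times C)/\Gamma,\qquad U_\ell=\pi_*\bigl(\boxtimes_{g\in\Gamma}V_{\lambda g}\bigr),$$
where $\lambda:E\to\Ql$ is any embedding. The trace of $U_\ell$ at a rational point is $0$ if the point has no rational preimage. If it has a rational preimage $((x_g),c)$, the trace is $\Tr_{E/\BQ}\prod_gg(t(x_g))$. So $U$ is a $\BQ$-system.

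\medskip

The variety $(Z^\Gamma\times C)/\Gamma$ is a probe for $U$, with the algebra of $\Gamma$-invariants in $\CA^{\otimes\Gamma}\otimes\BQ[L_C]$. To see that this algebra is of the required kind, note that, by Adams operations, an algebra generated by Chern classes is spanned by Chern characters $\on{ch}(\mathcal F)$. Its invariants are then spanned by the $\on{ch}(\pi_*\mathcal F)$.

\medskip

Doing the same for $Z'$, we get a datum which is bounded, by the K\"unneth formula. Its value on $(\alpha^{\otimes\Gamma},\alpha'^{\otimes\Gamma})$ is a fixed non-zero multiple of $\prod_g\beta_{\lambda g}(\alpha,\alpha')$. By Proposition~\ref{p:rat}, the polynomials
$$\prod_g\iota\circ\beta_{\lambda g}\quad\text{and}\quad\prod_g\beta_{\iota\lambda g}$$
on $\CA\times\CA'$ are proportional.

\medskip

A bilinear form of rank at least $2$ is an irreducible polynomial. So, if all the $\beta_\lambda$ have rank at least $2$, then $\iota\circ\beta_\lambda$ is proportional to $\beta_{\iota\lambda g}$ for \emph{some} $g\in\Gamma$.

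\sssec{}

Now let $\bD$ be as in Theorem~\ref{t:proj}. We use Frobenius to control $g$.

\medskip

For $q$ large, the function $t$ on $M_0(\BF_q)$ is non-zero, and it is proportional to $g\circ t$ only if $V_\lambda\simeq V_{\lambda g}$ on $M$ (a condition independent of $\lambda$). Indeed, by the trace formula and purity, the mean of $t\cdot\overline{g\circ t}$ tends to $0$ when these sheaves are not isomorphic, while the means of $|t|^2$ and $|g\circ t|^2$ tend to $1$. Fix such a $q$.

\medskip

Let $A$ be an elliptic curve, and let $\chi$ be a non-constant rank one sheaf of finite order on $A$. On $M^2\times A^2$, consider the system
$$V\boxtimes V^*\boxtimes\chi\boxtimes\chi^{-1}.$$
It has two probes. The first is the graph of the $q$-Frobenius of $M$ times the diagonal of $A$, with the section given by the Frobenius structure of $V$. The second is the diagonal of $M\times A$, with the identity section.

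\medskip

This datum is bounded, since all its cohomology vanishes. Each $x\in M_0(\BF_q)$ gives a common point $(x,x,0,0)$, with local pairings $\lambda(t(x))/\on{rk}V$ and $\lambda(\overline{t(x)})/\on{rk}V$. Let $\bD_F$ be the result of applying Lemma~\ref{l:blow} to these points.

\sssec{}

For $r\geq1$, let $\bD_r$ be the datum on $\BP^r$ with constant coefficients, $Z=Z'=\BP^r$, and $\CA=\CA'=\BQ[h]$. Its form is rational, of rank $r+1$.

\medskip

Apply Sect.~\ref{sss:norm} to $\bD\times\bD_F\times\bD_1$. If two non-zero tensor products are proportional, then so are their factors. Hence there is one $g$ for which $\iota\circ\beta_\lambda$ is proportional to $\beta_{\iota\lambda g}$, both for $\bD$ and for $\bD_F$.

\medskip

The statement for $\bD_F$ says that $t$ and $g\circ t$ are proportional on $M_0(\BF_q)$. So $V_{\iota\lambda g}\simeq V_{\iota\lambda}$ on $M$, and the forms $\beta_{\iota\lambda g}$ and $\beta_{\iota\lambda}$ of $\bD$ are proportional.

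\qed[Theorem~\ref{t:proj}]

\ssec{Proof of Proposition~\ref{p:rat}}

\sssec{}

Call a $\BQ$-system \emph{orthogonal} if each of its members is geometrically irreducible, is defined over $\BQ_\ell$, and carries a non-degenerate symmetric form defined over $\BQ_\ell$ and compatible with Frobenius.

\begin{lem}\label{l:orth}
Let $V$ be a $\BQ$-system with a probe $Z$. The geometrically irreducible summands $U_\ell\subset V_\ell$ with $H^0(Z,f^*U_\ell)\neq0$ form an orthogonal system.
\end{lem}

\begin{proof}
As $H^0(Z,f^*V_\ell)$ is a line, $U_\ell$ is unique, and hence stable under Frobenius. For any $\iota$, its companion occurs in the semisimplification of $V_{\ell'}$ and has a section on $Z$, so it is $U_{\ell'}$. This applies also to automorphisms $\iota$ of $\Ql$. Therefore the traces of $U_\ell$ are rational and independent of $\ell$.

\medskip

Let $r=\on{rk}U_\ell$. The $\BQ_\ell$-span of the monodromy is a central simple algebra of degree $r$. Its elements that are fixed on the left by $\pi_1(Z)$ form a right ideal of dimension $r$. So the algebra is split, and $U_\ell$ is defined over $\BQ_\ell$.

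\medskip

Being pure of weight $0$ with real traces, $U_\ell$ is self-dual. The duality is non-degenerate on the line $H^0(Z,f^*U_\ell)$, by semisimplicity. Hence it is symmetric.
\end{proof}

\sssec{}

The following will be proved in Sect.~\ref{s:disc}.

\begin{prop}\label{p:single}
Let $V$ be a $\BQ$-system on $(M,L)$, and let $Z\subset M$ be a subvariety of positive dimension with $\dim H^0(Z,V_\ell)=1$. Suppose that $\beta^{Z,Z}_\ell(L^i,L^i)$ is bounded for every $i$. Then $\beta_\ell^{Z,Z}(1,1)$ is a rational number independent of $\ell$.
\end{prop}

\sssec{}

Take a datum as in Proposition~\ref{p:rat}, and let $U$ be as in Lemma~\ref{l:orth}. If $U$ has no section on $Z'$, then $\beta_\ell=0$ for all $\ell$. Otherwise we may replace $V$ by $U$, identify it with its dual, and rescale the sections over $\Ql$ so that $s=s^\vee$ and $s'=s'^\vee$. By \eqref{e:w}, we then have
$$\beta^{Z,Z'}(\alpha,\alpha')=\beta^{Z',Z}(\alpha',\alpha).$$
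The product of the two sides is not affected by rescaling, so the datum remains bounded. We will show that $\iota\circ\beta_\ell=\pm\beta_{\ell'}$.

\sssec{}\label{sss:square}

Suppose first that $Z$ and $Z'$ are disjoint subvarieties of positive dimension. We claim that $\beta_\ell(1,1)^2$ is rational and independent of $\ell$.

\medskip

Let $C$ be a curve with a free involution. The system $V\boxtimes V$ descends to a $\BQ$-system on $(M\times M\times C)/S_2$, and $Z\times Z'\times C$ embeds into this quotient. The hypothesis of Proposition~\ref{p:single} holds for this subvariety, by the K\"unneth formula. The number in its conclusion is a fixed non-zero rational multiple of
$$\beta^{Z,Z}_\ell(1,1)\,\beta^{Z',Z'}_\ell(1,1)+\beta_\ell(1,1)^2.$$
The same proposition applies to $Z$ and to $Z'$, and the claim follows.

\sssec{}

We pass to the general case. Classes of different dimensions pair to zero. Multiply the datum by $\bD_r$ with $r\geq\dim Z,\dim Z'$, and replace a class $\alpha$ of dimension $i$ by $\alpha\otimes h^i$. In this way, it suffices to prove the assertion for the restriction of $\beta$ to classes of one dimension $r\geq1$.

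\medskip

The algebra $\CA$ is spanned by finitely many products of Segre classes. So there is a fiber product $g:\wt Z\to Z$ of projective bundles with $g_*\BQ[N]=\CA$, where $N\subset\on{Pic}(\wt Z)_\BQ$ is spanned by the tautological classes and by the divisor classes in $\CA$. Choose $g':\wt Z'\to Z'$ and $N'$ similarly. Using very ample classes from $N$ and $N'$, embed $\wt Z$ and $\wt Z'$ disjointly in some $\BP^R$, and hence in $M\times\BP^R$. Equip the latter with the class $L+ah$, where $a$ is a positive integer.

\medskip

Put $u=\dim\wt Z-r$ and $u'=\dim\wt Z'-r$. For very ample $H\in N$ and $H'\in N'$, cut $\wt Z$ by $u$ general members of $|H|$, and $\wt Z'$ by $u'$ general members of $|H'|$. By the Lefschetz theorem, the two resulting subvarieties still have one-dimensional $H^0$. They form a bounded datum, because $g_*\BQ[N]=\CA$ and $g'_*\BQ[N']=\CA'$. Their pairing is
$$\Phi_\ell(H,H',a)=\sum_{j\geq0}q_j\,a^{2j-R}\,\beta_\ell\bigl(g_*(H^uh^j),g'_*(H'^{u'}h^j)\bigr),$$
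with fixed $q_j\in\BQ^\times$.

\medskip

By Sect.~\ref{sss:square}, we have $(\iota\circ\Phi_\ell)^2=\Phi_{\ell'}^2$ on a Zariski dense set of $(H,H',a)$. Hence $\iota\circ\Phi_\ell=\pm\Phi_{\ell'}$, with a single sign. Now take the coefficient of $a^{-R}$. Since the classes $g_*(H^u)$ and $g'_*(H'^{u'})$ span the parts of $\CA$ and $\CA'$ of dimension $r$, we are done.

\qed[Proposition~\ref{p:rat}]

\section{Discriminants of vanishing cohomology}\label{s:disc}

In this section we prove Proposition~\ref{p:single}. By Lemma~\ref{l:orth}, we may work with an orthogonal system $U$ and with $\BQ_\ell$-coefficients. We may also take $L$ very ample. We write $\equiv$ for equality in $\BQ_\ell^\times$ modulo squares.

\ssec{Discriminants from Frobenius}

\sssec{}

Fix $\kappa\geq1$ with $n=2\kappa<d$, and set $e=d-n$. Let $Y\subset M$ be a smooth intersection of $e$ members of $|aL|$. Let $\Van_\ell(a)$ be the orthogonal complement of $H^n(M,U_\ell)$ in $H^n(Y,U_\ell)$. By hard Lefschetz, this is a non-degenerate quadratic space. Its isometry class depends only on $a$, because the family of all $Y$ is connected.

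\medskip

We have $\chi(Y,U_\ell)=\on{rk}U\cdot\chi(Y)$, see \cite{Il}. Therefore $\dim\Van_\ell(a)$ is a non-constant polynomial in $a$ with integer coefficients, independent of $\ell$.

\sssec{}

Let $Z\subset M$ be a disjoint union of $m\geq0$ subvarieties $Z_i$ of dimension $\kappa$. Suppose that each $H^0(Z_i,U_\ell)$ is a line, with generator $s_i$, and let $z_i\in H^{2d-n}(M,U_\ell)$ be the pushforward of $s_i$.

\medskip

If $Y\supset Z$, push the $s_i$ forward to $Y$ and project them to $\Van_\ell(a)$. The Gram matrix $G_\ell$ of these projections has entries
\begin{equation}\label{e:gram}
\delta_{ij}\,n_i\langle s_i,s_i\rangle-a^{-e}\int_Mz_i\cup L^{-e}z_j,\qquad n_i=\int_{Z_i}\frac{c(N_{Z_i/M})}{(1+aL)^e}.
\end{equation}
Here the first term is the intersection pairing on $Y$, and the second is the contribution of $H^n(M,U_\ell)$.

\begin{prop}\label{p:disc}
Let $a$ be sufficiently large in terms of $Z$. Suppose that $\dim\Van_\ell(a)-m$ is even, and that $\det G_\ell\neq0$ for all $\ell$. Then there exists $\delta\in\BQ^\times$ such that
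$$\det\Van_\ell(a)\equiv\delta\cdot\det G_\ell\quad\text{for all }\ell.$$
\end{prop}

\ssec{Proof of Proposition~\ref{p:disc}}

\sssec{}

Let $\Sigma=H^0(M,I_Z(aL))$, where $a$ is such that $I_Z((a-7)L)$ is globally generated. Then $\Sigma$ defines an immersion of $M-Z$, and any $8$ points of $M-Z$ impose independent conditions on $\Sigma$.

\medskip

On a subvariety that contains $Z$ and has dimension $>n$, a general element of $\Sigma$ cuts out a smooth divisor. Away from $Z$, this is Bertini's theorem. Along $Z$, it holds because the twisted conormal bundle is globally generated of rank $>\kappa$.

\medskip

Fix a smooth intersection $N$ of $e-1$ elements of $\Sigma$. Let $S\subset\Sigma$ be the dense open set of those $\sigma$ for which $Y_\sigma=N\cap\{\sigma=0\}$ is a smooth divisor. We take everything to be defined over a finite field. Since $\det G_\ell\neq0$, there is an orthogonal decomposition of lisse sheaves on $S$:
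\begin{equation}\label{e:dec}
H^n(Y_\sigma,U_\ell)=H^n(N,U_\ell)\oplus H^0(Z,U_\ell)(-\kappa)\oplus\mathcal R_\ell(-\kappa).
\end{equation}
The sheaf $\mathcal R_\ell$ is pure of weight $0$, carries a symmetric form, and has large even rank. Its Frobenius polynomials are rational and independent of $\ell$, because this is so for the other three terms.

\sssec{}

We claim that the geometric monodromy group of $\mathcal R_\ell$ contains the special orthogonal group. We use the theorem of Guralnick and Tiep \cite[Theorem~1.4]{GT}: for $W$ of large dimension, a reductive subgroup of $O(W)$ whose invariants in $W^{\otimes8}$ have the minimal possible dimension, namely $105$, contains $SO(W)$.

\medskip

Let $t$ be the trace function of $U$. For $\sigma\in\Sigma(\BF_q)$, set
$$\psi(\sigma)=\sum_{y\in(N-Z)(\BF_q)}t(y)\bigl(1_{\sigma(y)=0}-q^{-1}\bigr).$$

Let $\sigma\in S(\BF_q)$. For $i>n$, weak Lefschetz gives $H^i(Y_\sigma,U_\ell)\simeq H^{i+2}(N,U_\ell)(1)$. Hard Lefschetz gives
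$$H^n(N,U_\ell)\simeq H^{n+2}(N,U_\ell)(1),\qquad H^0(Z,U_\ell)(-\kappa)\simeq H^n(Z,U_\ell).$$
Hence the trace formulas for $Y_\sigma$, $N$ and $Z$, combined with \eqref{e:dec}, yield
$$q^{-\kappa}\psi(\sigma)=\Tr(\on{Frob}_\sigma,\mathcal R_\ell)+O(q^{-1/2}),$$
uniformly in $\sigma$.

\medskip

For $\sigma$ uniformly distributed in $\Sigma(\BF_q)$, the summands of $\psi$ have mean zero, and any eight of them are independent. So only those $8$-tuples of points in which each point is repeated contribute to the mean of $\psi^8$. This mean is therefore at most
$$105\Bigl(q^{-1}\sum_{y\in N(\BF_q)}t(y)^2\Bigr)^4+O(q^{3n})=(105+o(1))\,q^{4n},$$
where we have used that $U|_N$ is geometrically irreducible.

\medskip

Thus the mean of $\Tr(\on{Frob}_\sigma,\mathcal R_\ell)^8$ over $S(\BF_q)$ is at most $105+o(1)$. Up to $o(1)$, this mean is the trace of Frobenius on the geometric invariants of $\mathcal R_\ell^{\otimes8}$. The eigenvalues there have absolute value $1$, so the upper limit of the trace is the dimension. The monodromy group is reductive by purity, and the claim follows.

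\sssec{}

Fix one $\ell$. Since the rank is even, a general element of the special orthogonal group has no eigenvalue $\pm1$. By Chebotarev's theorem, there is a closed point of $S$ whose Frobenius element $F$ satisfies
$$\delta:=\det(F-F^{-1},\mathcal R_\ell)\neq0.$$
This number is rational and is the same for all $\ell$.

\medskip

The form $\langle(F-F^{-1})x,y\rangle$ on the stalk of $\mathcal R_\ell$ is alternating and non-degenerate, so its determinant is a square. Hence the symmetric form on the stalk has determinant $\equiv\delta$, for every $\ell$. It remains to apply \eqref{e:dec}.

\qed[Proposition~\ref{p:disc}]

\ssec{From square classes to numbers}

\begin{lem}\label{l:cheb}
Let $c_\ell\in\BQ_\ell$ be roots of one non-zero polynomial $P$ over $\BQ$. For a root $\gamma$ of $P$ and $\eta=(y,y')\in\BQ^2$, set
$$\varphi_\gamma(\eta)=(1-\gamma y)(1-\gamma y').$$
Let $\CY\subset\BQ^2$ be a set on which no $\varphi_\gamma$ vanishes. Suppose that:

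\smallskip

\noindent{\em(i)} For every $\ell$, the closure of $\CY$ in $\BQ_\ell^2$ contains $\BQ_\ell\times\{0\}$;

\smallskip

\noindent{\em(ii)} For every $\eta\in\CY$, there is $\delta(\eta)\in\BQ^\times$ with $\varphi_{c_\ell}(\eta)\equiv\delta(\eta)$ for all $\ell$.

\smallskip

\noindent Then $c_\ell$ is a rational number independent of $\ell$.
\end{lem}

\begin{proof}
We begin with an observation:

\medskip

\noindent$(*)$ If $\gamma\neq\gamma'$ are roots of $P$ in $\BQ_\ell$, then $\varphi_\gamma(\eta)\varphi_{\gamma'}(\eta)$ has odd valuation for some $\eta\in\CY$.

\medskip

Indeed, say $\gamma\neq0$. By (i), we can take $\eta$ close to $((1-\ell^j)/\gamma,0)$, with $j$ large and of suitable parity.

\medskip

For a root $\gamma\in\overline\BQ$, let $W_\gamma\subset\on{Gal}(\overline\BQ/\BQ)$ be the subgroup that fixes $\gamma$ and all the square roots $\sqrt{\delta(\eta)\varphi_\gamma(\eta)}$, $\eta\in\CY$. These subgroups cover the Galois group. For finitely many $\eta$ this follows from (ii) and Chebotarev's theorem, and the general case follows because $P$ has finitely many roots.

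\medskip

For $\gamma\neq\gamma'$, the intersection $W_\gamma\cap W_{\gamma'}$ has infinite index. Indeed, by $(*)$, its fixed field is ramified at every $\ell$ over which $P$ splits. So at most one $W_\gamma$ has finite index. The others have Haar measure zero. Hence some $W_\gamma$ is the entire group.

\medskip

This means that $\gamma\in\BQ$, and that each $\delta(\eta)\varphi_\gamma(\eta)$ is a square in $\BQ$. By (ii), $\varphi_{c_\ell}(\eta)\varphi_\gamma(\eta)$ is then a square in $\BQ_\ell$, for all $\ell$ and all $\eta\in\CY$. By $(*)$, $c_\ell=\gamma$.
\end{proof}

\sssec{}

Let $Z\subset M$ be a subvariety of dimension $j$ with $2j\leq d$, such that $H^0(Z,U_\ell)$ is a line. Let $s$ be a generator, and let $z$ be its pushforward to $M$. Set $e=d-2j+1$ and
$$c_\ell(Z)=\frac1{\langle s,s\rangle}\int_{M\times\BP^3}zh^2\cup(L+h)^{-e}(zh^2)\in\BQ_\ell.$$

\begin{prop}\label{p:c}
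If the family $c_\ell=c_\ell(Z)$ is bounded, then it is a rational number independent of $\ell$.
\end{prop}

\begin{proof}
Let $P$ be a non-zero polynomial over $\BQ$ that annihilates all $c_\ell$. Given positive integers $\mathbf b=(b_1,\dots,b_m)$, choose disjoint smooth rational curves $C_i\subset\BP^3$ of degrees $b_i$. We apply Proposition~\ref{p:disc} to the subvarieties $Z\times C_i\subset M\times\BP^3$, with $\kappa=j+1$.

\medskip

In \eqref{e:gram} we have $z_i=b_izh^2$ and $n_i=n(a,b_i)$. Here $n(a,b)$ is a polynomial with integer coefficients, of degree at most $1$ in $b$. For each $b>0$, it has degree exactly $\kappa$ in $a$. We obtain
$$\det G_\ell=\langle s,s\rangle^m\cdot\prod_in_i\cdot(1-c_\ell\,y(a,\mathbf b)),\qquad y(a,\mathbf b)=\sum_i\frac{b_i^2}{a^e\,n(a,b_i)}.$$
As $a\to\infty$, the real number $y(a,\mathbf b)$ tends to $0$. So, for $a$ large, $1-\gamma\,y(a,\mathbf b)\neq0$ for all roots $\gamma$ of $P$.

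\medskip

For even $a$, the parity $\epsilon$ of $\dim\Van_\ell(a)$ is constant. Let $\CY$ be the set of pairs $(y(a,\mathbf b),y(a,\mathbf b'))$, where the lengths of $\mathbf b$ and $\mathbf b'$ have parity $\epsilon$, and $a$ is even and large in terms of $\mathbf b$ and $\mathbf b'$. Proposition~\ref{p:disc} gives two expressions for $\det\Van_\ell(a)$. Comparing them, we get condition (ii) of Lemma~\ref{l:cheb}.

\medskip

To check (i), fix $\ell$ and $y_0\in\BQ_\ell$. Choose an even $a_0>0$ with $n(a_0,1)\neq0$, so divisible by $\ell$ that $y_0\,a_0^e\,n(a_0,1)\in\BZ_\ell$. Then $y_0$ is an $\ell$-adic limit of numbers $y(a_0,(1,\dots,1))$, and $0$ corresponds to the empty sequence.

\medskip

The parity of either sequence can be corrected by appending an entry $b=\ell^i$, since $b^2/n(a_0,b)\to0$ in $\BQ_\ell$ as $i\to\infty$. Finally, replace $a_0$ by a large even integer $a$ that is $\ell$-adically close to it. This proves (i), and Lemma~\ref{l:cheb} applies.
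\end{proof}

\ssec{Proof of Proposition~\ref{p:single}}

\sssec{}

Replacing $(M,Z)$ by $(M\times\BP^R,Z\times\on{pt})$ multiplies all the numbers involved by a fixed non-zero rational number. So we may assume that $d\geq2r+2$, where $r=\dim Z$. Write the pushforward of $s$ as
$$z=\sum_{i=0}^rL^{d-r-i}p_i,\qquad p_i\in H^{2i}(M,U_\ell)\text{ primitive},$$
and set
$$\pi_i=\frac1{\langle s,s\rangle}\int_Mp_i\cup L^{d-2i}p_i.$$

By \eqref{e:w}, $\beta^{Z,Z}(L^{r-j},L^{r-j})$ is a linear combination of $\pi_0,\dots,\pi_j$ with fixed non-zero rational coefficients. Hence the $\pi_i$ are bounded, and it suffices to show that they are rational and independent of $\ell$.

\medskip

This is clear for $\pi_0$. It is zero unless $U$ is geometrically constant, in which case it equals $(\deg Z)^2/\deg M$.

\sssec{}

For $1\leq j\leq r$, let $Z_j\subset Z$ be a smooth linear section of dimension $j$. Then $H^0(Z_j,U_\ell)$ is spanned by $s$, whose pushforward is $\sum_{i\leq j}L^{d-j-i}p_i$. The $\mathfrak{sl}_2$-modules generated by the $p_i$ are mutually orthogonal, so
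$$c_\ell(Z_j)=\sum_{i\leq j}\gamma_{ji}\,\pi_i,$$
with $\gamma_{ji}\in\BQ$ depending only on $d,j,i$. This family is bounded. By Proposition~\ref{p:c}, it is rational and independent of $\ell$. By induction on $j$, it remains to see that $\gamma_{jj}\neq0$.

\medskip

Put $m=d-2j\geq2$. Then $\gamma_{jj}$ is the coefficient $v$ in the solution of
$$(L+h)^{m+1}(uL+vh)=L^mh^2\quad\text{in }\BQ[L,h]/(L^{m+1},h^4).$$
This equation reads
$$\binom{m+1}2u+(m+1)v=1,\qquad\binom{m+1}3u+\binom{m+1}2v=0.$$
If $v$ were $0$, the second equation would give $u=0$, contradicting the first.

\qed[Proposition~\ref{p:single}]

\appendix

\section{Proof of Proposition~\ref{p:Hodge}}\label{s:Hodge}

\ssec{Construction of $J$}

\sssec{}

The harmonic metric decomposes the flat connection of $W$ as $D'+D''$, with
$$D'=\partial+\overline\theta,\qquad D''=\overline\partial+\theta.$$
Choose a K\"ahler form in the ample class. We use two results of Simpson \cite[Sect.~2]{Si1}. First, the Laplacians of $D'$, $D''$ and $D'+D''$ are proportional, and they commute with $L$ and $\Lambda$. Second, the principle of two types holds, so that
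\begin{equation}\label{e:types}
H^*(M,W)=(\ker D'\cap\ker D'')/\on{im}(D'D'').
\end{equation}

\sssec{}

Let $j$ be the antilinear map from $W$-valued forms to $W^*$-valued forms given by complex conjugation and the metric. The Higgs field of $W^*$ is minus the transpose of that of $W$. Hence
$$jD''=(\partial-\overline\theta)j,\qquad jD'=(\overline\partial-\theta)j.$$

Let $C$ act on forms of type $(a,b)$ by $\sqrt{-1}^{\,a-b}$, and set $J=Cj$. Then
$$JD''=\sqrt{-1}\,D'J,\qquad JD'=-\sqrt{-1}\,D''J.$$
So $J$ acts on \eqref{e:types}. Being an isometry, it also preserves harmonic forms.

\ssec{Verification of the properties}

\sssec{}

On forms, $J$ commutes with wedge products and pullbacks, and it conjugates integrals of top degree forms. Hence it commutes with Gysin maps, which are the transposes of pullbacks. For constant coefficients, it fixes the real classes of type $(a,a)$. This proves (a).

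\sssec{}

Compare \eqref{e:w} with Weil's formula for the Hodge star operator on the Lefschetz components of a form. On forms of degree $n$, we find
$$*=(-1)^{n(n+1)/2}\,wC.$$
Thus, on harmonic representatives, the form in (b) is $\int_Mx\wedge*jy$. This is the $L^2$ scalar product.

\qed[Proposition~\ref{p:Hodge}]

\end{document}
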